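\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\def\cK{{\mathcal K}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\eps{\varepsilon}
\def\ap{{\rm ap}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\fin{\begin{flushright}{\it Q.E.D.}\end{flushright}}

\begin{document}

\title[Instability of the Anti-de Sitter Universe]{The instability of the Anti-de Sitter Universe for the Einstein--Dirac system}
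\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein equations with cosmological constant $-\Lambda<0$, coupled to finitely many massive Dirac fields that are reflected at infinity. We prove that the Anti-de Sitter Universe is nonlinearly unstable under perturbations that are small in the $C^\infty$ topology. The mass is any positive number that is not an integer multiple of $\sqrt{\Lambda/3}$, and the number of fields depends only on this mass. For every $k$ there are smooth spherically symmetric data, of size $\eps$ in $C^k$, whose curvature exceeds $\eps^{-k}$ after a time $O(\eps^{-3}|\log\eps|)$. The region of large curvature is visible from infinity. The cause is a parametric resonance between a small oscillating Dirac star and the radial light rays.
\end{abstract}

\maketitle

\section{Introduction}

A field on the Anti-de Sitter space-time behaves as if it were enclosed in a box. For the Dirac field of mass $m$ this was made precise by Bachelot \cite{bachelot}. When $m^2\geq\Lambda/12$ there is a unique unitary dynamics, and below this value one has to choose a reflecting condition at infinity. With the usual conditions the hamiltonian has a discrete spectrum, so the linear waves do not decay. One then wants to know what happens when these waves are allowed to curve the space-time.

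Dafermos and Holzegel \cite{dh} conjectured that the Anti-de Sitter space is unstable when its boundary is reflecting. Bizo\'n and Rostworowski \cite{br} observed numerically, for a scalar field, that small smooth data transfer their energy to shorter and shorter scales. Moschidis proved that trapped spheres form from small data, for null dust with an inner mirror \cite{mos1} and for massless Vlasov matter \cite{mos2}, and he has announced a similar result for a scalar field. The data of \cite{mos1}, \cite{mos2} are small in a norm of low regularity: they consist of thin beams, and the short scales are present from the start. We know of no published proof, for any Einstein--matter system, that perturbations of the Anti-de Sitter space which are small together with all their derivatives can produce a large curvature.

We give such a proof for the Einstein--Dirac system in $3+1$ dimensions. We first build a small star from two concentric shells of fermions. We adjust the ratio of their charges so that one vibration of the star has the same period as a radial light ray bouncing between the center and infinity. When this vibration is excited, one ray attracts its neighbours, and a wave that follows it is blue-shifted at an exponential rate. We then place on this ray a wave packet that is smaller than any prescribed power of the amplitude of the star. The main work is to show that the star survives, and that the solution of the full nonlinear system stays smooth, until the packet has created an arbitrarily large curvature. We stop there, and we do not prove that a black hole forms afterwards.\\

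Part 2 describes the spherically symmetric metrics. In part 3 we write the Einstein--Dirac system and state the main result, Theorem \ref{main}. Part 4 deals with the hamiltonian and the Cauchy problem. The resonant star is constructed in part 5 and the wave packet in part 6. Part 7 contains the energy estimates and the proof of the theorem. An appendix treats the regularity at the center and at infinity.\\

Let us finally indicate the related works and the origin of our tools. The Dirac modes on the Anti-de Sitter space are computed in \cite{cota}. The spherically symmetric Einstein--Dirac system is due to Finster, Smoller and Yau \cite{fsy1}, \cite{fsy2}; its time-dependent form appears in \cite{vc}, \cite{zh}. With $\Lambda=0$ and $m=0$, Tresoldi \cite{tres} proved the stability of the Schwarzschild exterior for this system. Kehle and Moschidis \cite{km} obtained the inflation of high Sobolev norms for a quasilinear wave equation on a fixed Schwarzschild--Anti-de Sitter background. The exchange of energy between crossing shells, which underlies our blue shift, is analysed in \cite{dfly}, \cite{mos1}, \cite{mos2}. The exponential amplification of linear waves along an attracting periodic ray is classical for cavities with a moving wall \cite{cooper}, \cite{llave}; see also \cite{cr}. Our formal series are of the kind used in \cite{bbgll}, \cite{cev}, \cite{mr}. The use of approximate solutions of high order to prove an instability follows Grenier \cite{grenier}, and the correction of an energy by a normal form follows \cite{hitw}, \cite{shatah}.

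\section{Spherically symmetric perturbations of the Anti-de Sitter space-time}

We choose units in which the Newton constant is $1$ and $\Lambda=3$. On $\RR_t\times\RR^3$ we write the area radius as $r=\tan x$, and we put
$$
I:=\left]0,\frac\pi2\right[,\qquad y:=\frac\pi2-x,\qquad \nu(x):=\frac{\cos^3x}{\sin x}.
$$
A prime denotes $\partial_x$. We consider the metrics
\begin{equation}\label{metric}
g=\frac1{\cos^2x}\left(\sigma^2A\,dt^2-A^{-1}dx^2-\sin^2x\;g_{S^2}\right),\qquad A=1-2\nu M,
\end{equation}
where $\sigma$ and $M$ depend on $(t,x)$ and satisfy
\begin{equation}\label{bcg}
M(t,0)=0,\qquad\sigma(t,\pi/2)=1.
\end{equation}
The function $M$ is the renormalized Hawking mass. The Anti-de Sitter metric $g_0$ corresponds to $M=0$, $\sigma=1$, and $g$ induces the same conformal metric at infinity as $g_0$. As long as $A>0$, no sphere of symmetry is trapped.

The tangent plane to a sphere of symmetry is an eigenvector of the curvature operator acting on bivectors. The eigenvalue, normalized to be $-1$ for $g_0$, is $-1+2M/r^3$. Hence $2M/r^3$ is a scalar invariant of the curvature, which vanishes for $g_0$.

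If the matter has energy density $\mathsf e$ and radial pressure $\mathsf p$, two of the Einstein equations are
\begin{equation}\label{ein}
M'=4\pi r^2(1+r^2)\,\mathsf e,\qquad \sigma'/\sigma=4\pi rA^{-1}(\mathsf e+\mathsf p).
\end{equation}
When the stress tensor is conserved and the solution is regular at the center, the Bianchi identities give the other ones: their $t$ component yields the $tx$ equation, and then their $x$ component yields the angular equation.

We shall constantly use the functions
$$
c:=\sigma A,\qquad b:=\sigma\sqrt A .
$$
The radial light rays solve $\dot x=\pm c$. If $c$ is extended as an even $\pi$-periodic function of $x$, a ray that crosses the center and is reflected at infinity unfolds into a solution of $\dot s=c(t,s)$, $s\in\RR$. For $g_0$ all these rays have period $\pi$.

\section{The Einstein--Dirac system}

A single spinor field cannot be spherically symmetric, but a filled shell of $2\kappa$ fields with angular momentum $\kappa-\frac12$ has a spherically symmetric stress tensor \cite{fsy2}. We take three shells, with integers $\kappa_1,\kappa_2,\kappa_3\geq5$ and a common mass $m>0$. Let $(\Upsilon_{j,n})_{1\leq n\leq2\kappa_j}$ be an orthonormal basis of the spinor harmonics of orbital degree $\kappa_j-1$ and total angular momentum $\kappa_j-\frac12$. In the cartesian orthonormal frame and the Pauli--Dirac representation, the fields are
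\begin{equation}\label{ansatz}
\Psi_{j,n}=\frac{A^{1/4}\cos^{3/2}x}{\sqrt{2\kappa_j}\,\sin x}
\begin{pmatrix}\psi_j^1(t,x)\,\Upsilon_{j,n}(\hat x)\\ i\psi_j^2(t,x)\,(\vec\sigma\cdot\hat x)\Upsilon_{j,n}(\hat x)\end{pmatrix},\qquad\hat x\in S^2,
\end{equation}
where $\vec\sigma$ denotes the Pauli matrices. The unknown is $\psi=(\psi_1,\psi_2,\psi_3)$, with $\psi_j\in\CC^2$. On the $j$-th shell we put
$$
J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
V:=\begin{pmatrix}m/\cos x&\kappa_j/\sin x\\ \kappa_j/\sin x&-m/\cos x\end{pmatrix},
$$
so that $JV=-VJ$. For real functions $f_1,f_2$ we define
$$
L(f_1,f_2):=f_1J\partial_x+\tfrac12f_1'J+f_2V,\qquad H_0:=L(1,1).
$$
Let $Z:=\Re\,\psi^*J\psi'$ and $Y:=\psi^*V\psi$, summed over the shells. The usual separation of variables (\cite{fsy2}, \cite{vc}, \cite{zh}) gives
$$
4\pi r^2(1+r^2)\,\mathsf e=AZ+\sqrt A\,Y,\qquad 4\pi r^2(1+r^2)\,\mathsf p=AZ .
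$$
By (\ref{ein}), the Einstein--Dirac system becomes
\begin{gather}
i\partial_t\psi=H[\psi]\psi,\qquad H[\psi]:=L(c,b),\label{dirac}\\
M'=AZ+\sqrt A\,Y,\qquad \sigma'/\sigma=\nu\big(2Z+Y/\sqrt A\big).\label{constr}
\end{gather}
We note two consequences of (\ref{constr}):
\begin{equation}\label{cM}
\sigma M'=\Re\,\psi^*H[\psi]\psi,\qquad c'/c=-\nu Y/\sqrt A-2\nu'M/A .
\end{equation}
We ask that $\psi(t)$ belong to
$$
\cH^1:=\left\{\psi\in L^2(I);\;H_0\psi\in L^2(I),\;\psi(\pi/2)=0\right\}.
$$
According to \cite{bachelot}, the condition $\psi(\pi/2)=0$ is automatic for the heavy fermions, $m\geq\frac12$. For $m<\frac12$ it removes the branch $y^{-m}$, and it is one of the two bag conditions studied there. A {\it smooth solution} is a function $\psi\in C^\infty([0,T];\cH^1)$ that solves (\ref{dirac}), (\ref{constr}), (\ref{bcg}), and for which $g$ and the $\Psi_{j,n}$ are smooth on $[0,T]\times\RR^3$. We measure its initial size by
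$$
\mathbf D_k:=\sum_{l\leq k}\Big(\|\partial_t^l\psi(0)\|_{L^2(I)}+\sup_{\{t=0\}}|\nabla^l(g-g_0)|+\max_{j,n}\sup_{\{t=0\}}|\nabla^l\Psi_{j,n}|\Big).
$$
Here $\nabla$ is the space-time connection of $g_0$, and the components are taken in its static orthonormal frame.

\begin{Theorem}[{\bf Main result}]\label{main}
Let $m>0$, $m\notin\NN$. There exist $\kappa_1,\kappa_2,\kappa_3$, depending only on $m$, with the following property. For every $k\in\NN$ there is $C>0$ such that, for all sufficiently small $\eps>0$, the Einstein--Dirac system has a smooth solution on an interval $[0,T+\pi]$, with $T\leq C\eps^{-3}|\log\eps|$, that satisfies
\begin{gather}
\mathbf D_k\leq C\eps,\label{small}\\
\sup_{\{t=T\}}\frac{2M}{r^3}\geq\eps^{-k},\label{large}\\
|A-1|+|\sigma-1|\leq C\eps^2\quad\text{on }[0,T+\pi]\times I.\label{close}
\end{gather}
\end{Theorem}

Thus every neighbourhood of the Anti-de Sitter data in the $C^\infty$ topology contains data whose developments have an arbitrarily large curvature. By (\ref{close}) no sphere of symmetry is trapped, and the outgoing radial rays that start from $\{t=T\}$ reach infinity before the time $T+\pi$. The large curvature is therefore not hidden by a horizon.

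\begin{Remark}
{\rm The principal part of our solutions contains only modes of positive frequency, so the instability does not come from the indefinite sign of the Dirac energy. The hypothesis $m\notin\NN$ prevents resonances between positive and negative frequencies. We do not treat the integer masses, and we have not tried to find the smallest admissible $\kappa_j$.}
\end{Remark}

In the proof, the shells $1$ and $2$ form the star. Its amplitude is $\eps$, and it vibrates with amplitude $\eps^2$. The metric then oscillates with amplitude $\eps^3$, and this is the rate of the blue shift. The shell $3$, for which we take $\kappa_3=5$, carries the wave packet.

\section{The hamiltonian and the Cauchy problem}

We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and the scalar product of $L^2(I)$, antilinear in the first variable, and we put
$$
\|\psi\|_{\pm1}:=\|H_0^{\pm1}\psi\|,\qquad[\psi]_\alpha:=\|x^{-\alpha}H_0\psi\|,\qquad
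\cY:=x^3L^\infty(I),\qquad\cX:=H_0^{-1}\cY .
$$
The first lemma concerns one shell, and $\lambda:=\kappa+m$.

\begin{Lemma}\label{free}
The operator $H_0$ with domain $\cH^1$ is self-adjoint. It has an orthonormal basis of real eigenvectors $e_l\in\cX$, $l\in\ZZ$, with eigenvalues
\begin{equation}\label{spec}
\omega_l=\tfrac12+\lambda+2l\quad(l\geq0),\qquad\omega_{-l}=\tfrac12-\lambda-2l\quad(l\geq1).
\end{equation}
For $l\geq1$ we have
\begin{equation}\label{rec}
\cos2x\;e_l=\tfrac12(e_{l+1}+e_{l-1})+r_l,\qquad\|r_l\|\lesssim l^{-2},
\end{equation}
where $r_l$ is a combination of the $e_n$ with $\big||n|-l\big|\leq1$. For $\psi\in\cH^1$,
\begin{align}
\|x^{-\alpha-1}\psi\|+\|x^{-\alpha}y\psi'\|+\|x^{-\alpha-1/2}\psi\|_\infty&\lesssim[\psi]_\alpha,&&0\leq\alpha\leq\kappa-1,\label{hardy}\\
\|x^{-\alpha-1}\psi\|_\infty+\|x^{-\alpha}y\psi'\|_\infty&\lesssim\|x^{-\alpha}H_0\psi\|_\infty,&&0\leq\alpha\leq3.\label{hardyinf}
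\end{align}
\end{Lemma}

{\it Proof of Lemma \ref{free}.} We write $\psi=e^{-xJ/2}(U,\tilde U)^T$ and $\phi:=\sin^\kappa x\cos^mx$. In these components
\begin{equation}\label{rot}
H_0=\begin{pmatrix}\frac12+\lambda&D^*\\D&\frac12-\lambda\end{pmatrix},\qquad
V=\begin{pmatrix}\lambda&\phi'/\phi\\ \phi'/\phi&-\lambda\end{pmatrix},
\end{equation}
with $D=-\phi\,\partial_x\phi^{-1}$ and $D^*=\phi^{-1}\partial_x\phi$. If $\psi\in\cH^1$, the functions $F_1=D^*\tilde U$ and $F_2=DU$ are in $L^2$. Since $\tilde U$ is square integrable near $0$ and vanishes at $\pi/2$,
$$
\tilde U=\phi^{-1}\int_0^x\phi F_1=-\phi^{-1}\int_x^{\pi/2}\phi F_1,\qquad U=\phi\Big(C-\int_{\pi/4}^xF_2/\phi\Big).
$$
The inequalities of Hardy and of Cauchy--Schwarz give (\ref{hardy}), and a direct integration gives (\ref{hardyinf}), with an additional term $\|x^{-\alpha}\psi\|$, respectively $\|x^{-\alpha}\psi\|_\infty$, on the right. By induction on $\alpha$ this term can be replaced by $\|\psi\|$.

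The functions $U_l=\phi\,p_l(\cos2x)$, where $p_l$ is the normalized Jacobi polynomial of indices $(\kappa-\frac12,m-\frac12)$, form an orthonormal basis, and $D^*DU_l=((\lambda+2l)^2-\lambda^2)U_l$. The functions $\tilde U_l=DU_l/\|DU_l\|$, $l\geq1$, are the products of $\phi\sin2x$ with the Jacobi polynomials of degree $l-1$ and indices $(\kappa+\frac12,m+\frac12)$. They also form an orthonormal basis. The eigenvectors of $H_0$ are therefore
$$
e_l=(\cos\vartheta_l\,U_l,\;\sin\vartheta_l\,\tilde U_l),\qquad e_{-l}=(-\sin\vartheta_l\,U_l,\;\cos\vartheta_l\,\tilde U_l),\qquad\cos2\vartheta_l=\frac{\lambda}{\lambda+2l},
$$
with the eigenvalues (\ref{spec}). The operator $H_0$ is symmetric on $\cH^1$, and it is closed thanks to the $L^\infty$ bound. So it is self-adjoint and invertible, and the term $\|\psi\|$ can be dropped. Finally, the coefficients of the three-term recurrence of the orthonormal Jacobi polynomials are $\frac12+O(l^{-2})$ off the diagonal and $O(l^{-2})$ on it \cite{szego}, and $\vartheta_{l+1}-\vartheta_l=O(l^{-2})$. This gives (\ref{rec}).
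\fin

We put $|f_1,f_2|_*:=\|f_1/y\|_\infty+\|f_2/y\|_\infty+\|xf_1'\|_\infty$. By Lemma \ref{free}, the operator $L=L(f_1,f_2)$ is symmetric on $\cH^1$, it maps $\cX$ into $\cY$, and $\|x^{-\alpha}L\psi\|\lesssim|f_1,f_2|_*[\psi]_\alpha$. When $|f_1,f_2|_*$ is small, $H_0+L$ is self-adjoint on $\cH^1$, and a Neumann series gives, on each shell,
\begin{equation}\label{ell}
[\psi]_\alpha\lesssim\|x^{-\alpha}(H_0+L)\psi\|,\qquad0\leq\alpha\leq\kappa-1 .
\end{equation}
If $\Gamma(x)$ is a Lipschitz matrix that commutes (upper sign) or anticommutes (lower sign) with $J$, then
\begin{equation}\label{comm}
L(f_1,f_2)\Gamma\mp\Gamma L(f_1,f_2)=f_1J\Gamma'+f_2(V\Gamma\mp\Gamma V).
\end{equation}
Hence $\Gamma$ preserves $\cH^1$ when $V\Gamma\mp\Gamma V$ is bounded. In particular, every Lipschitz matrix that vanishes at both ends of $I$ preserves $\cH^1$.

\begin{Lemma}\label{met}
There is $\eps_0>0$ such that (\ref{constr}), (\ref{bcg}) define an even, bounded, real analytic map $\psi\mapsto(c-1,b-1)$ on $\{\|\psi\|_1<2\eps_0\}$, with bounded derivatives, for the norm $|\cdot|_*$. We have $|c-1,b-1|_*\lesssim\|\psi\|_1^2$, and
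$$
(dH[\psi]h)\chi=\cT_\psi(\psi,h,\chi),
$$
where $\cT_\psi$ is $\RR$-trilinear and satisfies
\begin{equation}\label{tri}
\|\cT_\psi(\xi,h,\chi)\|\lesssim[\xi]_\alpha\,\|x^{\alpha+\beta-1}h\|\,[\chi]_\beta,\qquad\alpha,\beta\in\{0,\tfrac12\}.
\end{equation}
The map $\psi\mapsto\cT_\psi$ is even and analytic for these four norms. If $\psi$ is small in $\cX$, then $c'/\sin2x$ and $(b-c)V$ are Lipschitz functions that depend analytically on $\psi$, and $(b-c)V$ vanishes at both ends of $I$.
\end{Lemma}

{\it Proof of Lemma \ref{met}.} Let $E:=Z+Y=\Re\,\psi^*H_0\psi$. By (\ref{hardy}),
$$
\|E/x\|_{L^1}+\|yY/x\|_{L^1}+\|yY\|_\infty\lesssim\|\psi\|_1^2 .
$$
We solve $M=\int_0^x\big(AE+(\sqrt A-A)Y\big)$ by the analytic implicit function theorem, for the norm $\|M/x\|_\infty+\|M/x^2\|_{L^1}$. Then we obtain $c$ from (\ref{cM}) and $c(\pi/2)=1$, and $b=c/\sqrt A$. This proves the assertions on $(c,b)$. If $\psi\in\cX$, (\ref{hardyinf}) gives $M'=O(x^7)$, and shows that $M/x^3$ and $y^2Y/x^2$ are Lipschitz. The last assertion then follows from (\ref{cM}).

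Let $\delta$ denote the derivative in the direction $h$. From (\ref{constr}),
$$
(\sigma\,\delta M)'=c\,\delta Z+b\,\delta Y=(c\,\Re\,\psi^*Jh)'+2\Re\,h^*H[\psi]\psi .
$$
So $\delta M$ and $\delta\log c$ are the values at $\xi=\psi$ of the functions $\mu$ and $\ell$ defined by
\begin{gather*}
\sigma\mu=c\,\Re\,\xi^*Jh+2\int_0^x\Re\,h^*H[\psi]\xi,\\
\ell'=-2\nu A^{-1/2}\Re\,\xi^*Vh-\big(\nu^2YA^{-3/2}+2\nu'A^{-2}\big)\mu,\qquad\ell(\pi/2)=0,
\end{gather*}
and we can take
$$
\cT_\psi(\xi,h,\chi):=\ell\,H[\psi]\chi+\tfrac12c\,\ell'J\chi+b\nu A^{-1}\mu V\chi .
$$
Both $\ell'$ and $\nu\mu V$ are dominated by $G:=x^{-2}\big(|\xi||h|+\int_0^x|h|\,|H[\psi]\xi|\big)$. By (\ref{hardy}) and the Minkowski inequality,
$$
\|x^{\beta+1/2}G\|+\|x^\beta G\|_{L^1}\lesssim[\xi]_\alpha\|x^{\alpha+\beta-1}h\|.
$$
Since $|\ell|\lesssim x^{-\beta}\|x^\beta G\|_{L^1}$ and $|\chi|\lesssim x^{\beta+1/2}[\chi]_\beta$, we get (\ref{tri}). All the coefficients are analytic in $\psi$ for the norms that we have used.
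\fin

We shall use (\ref{tri}) together with the inequalities $\|x^{-1}h\|\lesssim\|h\|_1$ and $\|x^{-1/2}h\|^2\lesssim\|h\|\|h\|_1$. To avoid the compatibility conditions, we produce our data by means of a source that is switched off before $t=0$. So we consider
\begin{equation}\label{forced}
i\partial_t\psi=H[\psi]\psi+F,\qquad F\in C^\infty(\RR;x^{1/2}L^2).
\end{equation}

\begin{Proposition}\label{cauchy}
Let $\psi\in C^\infty([t_{-1},t_0];\cH^1)$, $t_{-1}<t_0$, solve (\ref{forced}) with $\|\psi\|_1<\eps_0$. Then $\psi$ extends in a unique way, in the same class, as long as $\|\psi\|_1\leq\eps_0$ and $\|\partial_t^2\psi\|$ stays bounded. If $j\geq2$ and
$$
\delta:=\sum_{l\leq j}\big(\|\partial_t^l\psi(t_0)\|+\sup_{[t_0,t_0+1]}\|x^{-1/2}\partial_t^lF\|\big)
$$
is small enough, then $\psi$ exists on $[t_0,t_0+1]$ and satisfies $\sum_{l<j}\|\partial_t^l\psi\|_1\lesssim\delta$ there.
\end{Proposition}

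{\it Proof of Proposition \ref{cauchy}.} For $j\geq1$ we have
$$
(i\partial_t-H[\psi])\partial_t^j\psi=\cT_\psi(\psi,\partial_t^j\psi,\psi)+R_j+\partial_t^jF,
$$
where $\|R_j\|$ is bounded by a sum of products $\prod\|\partial_t^{j_n}\psi\|_1$ with $1\leq j_n<j$ and $\sum j_n=j$. From (\ref{ell}) and (\ref{tri}) we get
\begin{align*}
\tfrac d{dt}\|\partial_t^j\psi\|&\lesssim[\psi]_{1/2}^2\|\partial_t^j\psi\|+\|R_j\|+\|\partial_t^jF\|,\\
\|\partial_t^j\psi\|_1&\lesssim\|\partial_t^{j+1}\psi\|+\eps_0^2\|\partial_t^j\psi\|_1+\|R_j\|+\|\partial_t^jF\|,\\
[\psi]_{1/2}&\lesssim\|\partial_t\psi\|_1+\|x^{-1/2}F\|.
\end{align*}
For small $\eps_0$ these inequalities close at the level of $\|\partial_t^2\psi\|$. For $j\geq3$ the term $R_j$ is at most linear in $\partial_t^{j-1}\psi$, so the higher norms obey linear Gronwall inequalities. This gives the a priori bounds, and also the last assertion.

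To construct the solution, we start from any smooth extension $\psi^{(0)}$ of $\psi$ and we solve
$$
i\partial_t\psi^{(n+1)}=H[\psi^{(n)}]\psi^{(n+1)}+F,\qquad\psi^{(n+1)}=\psi\text{ for }t\leq t_0 .
$$
The difference $\psi^{(n+1)}-\psi^{(0)}$ solves a linear equation whose generator is a smooth family of invertible self-adjoint operators with the fixed domain $\cH^1$, and whose source is smooth and vanishes for $t\leq t_0$. Such an equation has a solution in $C^\infty(\cH^1)$ \cite{kato}. The inequalities above bound the iterates and all their time derivatives, on an interval that depends only on $F$ and $\|\partial_t^2\psi(t_0)\|$. By (\ref{tri}),
$$
\|(H[\psi^{(n)}]-H[\psi^{(n-1)}])\psi^{(n)}\|\lesssim\|\psi^{(n)}-\psi^{(n-1)}\|.
$$
Hence the iterates converge in $C^0(L^2)$, and their limit is in $C^\infty(\cH^1)$. The same estimate gives the uniqueness.
\fin

\section{A resonant Dirac star}

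In this part only the shells $1$ and $2$ are present. We call {\it source} a pair of functions $S=(M,Y)$. Two spinors $z,h$ define the source
\begin{equation}\label{source}
S(z,h):=\Big(\tfrac12\int_0^x\big(z^*H_0h+(H_0z)^*h\big),\;z^*Vh\Big)=\Big(\tfrac12z^*Jh+\int_0^x(H_0z)^*h,\;z^*Vh\Big).
\end{equation}
We put
\begin{gather*}
c[S]:=\int_x^{\pi/2}(\nu Y+2\nu'M),\qquad L[S]:=L\big(c[S],\,c[S]+\nu M\big),\\
B(S,\tilde S):=\int_I\big(2\nu'M\tilde M+\nu M\tilde Y+\nu\tilde MY\big)dx .
\end{gather*}
Formula (\ref{cM}) and an integration by parts give
\begin{equation}\label{quartic}
H[\psi]=H_0+L[S(\psi,\psi)]+O(\|\psi\|_1^4),\qquad\langle z,L[S]h\rangle=B(S,S(z,h)).
\end{equation}
Moreover $B(S,(f,0))=\int_Ic[S]f'$ when $f(0)=0$.

Let $e_l^j$, $\omega_l^j$ be the eigenvectors and eigenvalues of the $j$-th shell, and let $S^j_{ln}:=S(e_l^j,e_n^j)$. Given amplitudes $a_1,a_2>0$, we define
$$
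S_0:=\sum_ja_j^2S_{00}^j,\qquad c_0:=c[S_0],\qquad S_*:=\Big(\frac{2x}\pi,0\Big),\qquad\bar c:=B(S_0,S_*)=\frac2\pi\int_Ic_0 .
$$
For $l\geq1$ we introduce the real symmetric $2\times2$ matrices
$$
(Q_l)_{ij}:=\delta_{ij}B\big(S_0,\,S^j_{ll}-S^j_{00}-2lS_*\big)+a_ia_jB(S^i_{0l},S^j_{0l}).
$$
To leading order, the light rays bounce with frequency $2+2\eps^2\bar c$ in the field of the static star $\eps(a_je_0^j)_j$, and $\eps^2Q_l$ measures the difference between the frequencies of its $l$-th vibrations and $l$ times this value. Given $u\in\RR^2$, we also put
$$
c_1:=2c\Big[\sum_ja_ju_jS^j_{01}\Big],\qquad\hat c:=\frac2\pi\int_Ic_1\cos2x\,dx .
$$

\begin{Lemma}\label{limit}
As $l\to\infty$, $Q_l$ tends to the diagonal matrix with entries $\omega_0^j\bar c-B(S_0,S_{00}^j)$.
\end{Lemma}

{\it Proof of Lemma \ref{limit}.} Let $f$ be a Lipschitz function with mean $\bar f$ on $I$, and let $F:=\int_0^x(f-\bar f)$. By (\ref{comm}),
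$$
[H_0,FJ]=-(f-\bar f)-2FJV,\qquad H_0\,FJV+FJV\,H_0=-(FV)',
$$
and $(FV)'$ is bounded. Taking expectations we obtain
$$
\omega_l\langle e_l,(f-\bar f)e_l\rangle=\langle e_l,(FV)'e_l\rangle .
$$
In particular $|e_l|^2dx$ tends weakly to the uniform measure on $[0,\pi/2]$. If a Lipschitz matrix $\Gamma$ anticommutes with $J$ and vanishes at both ends, then (\ref{comm}) gives $\langle e_l^i,\Gamma e_l^j\rangle=O(1/l)$. After a cut-off near the ends, we deduce that $\langle e_l,\Gamma e_l\rangle\to0$ for any bounded $\Gamma$ that is smooth in $I$ and anticommutes with $J$. With $f=c_0$ and $S_0=(M_0,Y_0)$ we get
$$
B(S_0,S_{ll}^j)-\omega_l^j\bar c=\big\langle e_l^j,\big((FV)'+\nu M_0V\big)e_l^j\big\rangle\longrightarrow0 .
$$

It remains to show that $B(S(z,h),S(z,h))\to0$ for $z=(a_je_0^j)_j$ and $h=(\xi_je_l^j)_j$, with $\xi\in\RR^2$ fixed. We put
\begin{equation}\label{PRY}
P:=z^*Jh,\qquad R:=z^*h,\qquad Y:=z^*Vh,\qquad\tilde Y:=z^*VJh .
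\end{equation}
Since $h$ tends weakly to $0$, (\ref{source}) shows that our quantity is $\int(\frac12\nu'P^2+\nu PY)+o(1)$. The eigenvalue equations give $P'=2lR$ and $R'=-2lP-2\tilde Y$, hence
$$
\tfrac12\nu'P^2+\nu PY=\tfrac14\big(\nu(P^2+R^2)\big)'+\tfrac14\nu'(P^2-R^2)+\nu(PY+R\tilde Y).
$$
The first term has integral zero. The rest changes sign when $h$ is replaced by $Jh$. So it equals $h^*\Gamma h$ for a Lipschitz matrix $\Gamma$ that anticommutes with $J$ and vanishes at both ends, and its integral is $O(1/l)$.
\fin

\begin{Proposition}\label{tune}
For any $m>0$ there exist $\kappa_1,\kappa_2\geq5$, $a_1,a_2>0$ and $u\in\RR^2$ such that $Q_1u=0$, $\hat c\neq0$, and $Q_l$ is invertible for $l=2$ and for all large $l$.
\end{Proposition}

{\it Proof of Proposition \ref{tune}.} We first consider one shell and let $\kappa\to\infty$, the mode numbers being fixed. We put $\zeta:=\kappa\cos^2x$ and $d:=m+\frac12$. In the components (\ref{rot}), $e_l$ is proportional to $\phi\,(p_l,-\partial_xp_l/(2\lambda+2l))$. Hence, if $S_{ln}=(M,Y)$, each of the measures $\kappa^{-1}M'dx$ and $\kappa^{-1}Ydx$ is the product of $\zeta^{d-1}(1-\zeta/\kappa)^{\kappa-1/2}d\zeta$ with a polynomial in $\zeta$, whose coefficients have expansions in integer powers of $1/\kappa$. Both measures tend to $\ell_l\ell_n\,\zeta^{d-1}e^{-\zeta}d\zeta/\Gamma(d)$, where the $\ell_l$ are the orthonormal Laguerre polynomials. We also have $\nu=(\zeta/\kappa)^{3/2}(1-\zeta/\kappa)^{-1/2}$. Let $\EE$ be the expectation for independent variables $\zeta,\tilde\zeta$ with the Gamma law of shape $d$, and let $\mathsf k:=\min(\zeta,\tilde\zeta)^{3/2}$. For these sources an integration by parts gives
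$$
B(S,\tilde S)=\int\nu\big(M(\tilde Y-2\tilde M')+\tilde M(Y-2M')\big),\qquad
B(S,(f,0))=\int\Big(\nu fY+2M'\int_x^{\pi/2}\nu'f\Big),
$$
and we obtain
\begin{align}
B(S_{ln},S_{l'n'})&=-\kappa^{1/2}\,\EE\big[\mathsf k\,(\ell_l\ell_n)(\zeta)(\ell_{l'}\ell_{n'})(\tilde\zeta)\big]+C\kappa^{-1/2}+O(\kappa^{-3/2}),\label{as1}\\
B(S_{ln},(1,0))&=-\kappa^{-1/2}\,\EE[\zeta^{3/2}\ell_l\ell_n]+O(\kappa^{-3/2}),\label{as2}\\
B(S_{ln},(f,0))&=-\tfrac12\kappa^{-1}\,\EE[\zeta^2\ell_l\ell_n]+O(\kappa^{-2})\qquad\text{if }f=y+O(y^3),\label{as3}\\
B(S_{ln},\tilde S)&=O(\kappa^{-1-m})\qquad\text{if }\tilde M=O(y^{2m+1}),\;\tilde Y=O(y^{2m}).\label{as4}
\end{align}
We introduce the numbers
$$
\beta_l:=-\EE\big[\mathsf k\,\big(\ell_l(\zeta)^2-1+\ell_l(\zeta)\ell_l(\tilde\zeta)\big)\big],\qquad\alpha_l:=\EE\big[\zeta^{3/2}(\ell_l^2-1)\big].
$$
We have $\ell_1=(\zeta-d)/\sqrt d$, so $\beta_1=-\EE[\mathsf k((\zeta+\tilde\zeta-2d)^2/2d-1)]$. Under the weight $\mathsf k$, which is homogeneous, $\zeta+\tilde\zeta$ has the Gamma law of shape $2d+\frac32$. The moments of the Gamma laws then give
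\begin{equation}\label{signs}
\beta_1=-\frac{15}{8d}\,\EE[\mathsf k]<0,\qquad\alpha_2-2\alpha_1=\frac{105}{32\,d(d+1)}\,\EE[\zeta^{3/2}]>0 .
\end{equation}

{\it Choice of $\kappa_1$.} Since $S_*=(1,0)-\frac2\pi(y,0)$, we have for one shell
\begin{align*}
s_l&:=B(S_{00},S_{ll}-S_{00}-2lS_*)+B(S_{0l},S_{0l})\\
&\phantom{:}=\beta_l\kappa^{1/2}+C_l\kappa^{-1/2}-\tfrac{2l}\pi d(d+1)\kappa^{-1}+O(\kappa^{-3/2}),\\
s_*&:=-2B(S_{00},S_*)=2\kappa^{-1/2}\EE[\zeta^{3/2}]+O(\kappa^{-1}),\\
s_\infty&:=\omega_0B(S_{00},S_*)-B(S_{00},S_{00})=\kappa^{1/2}\EE[\mathsf k-\zeta^{3/2}]+O(1).
\end{align*}
The coefficient of $\kappa^{-1}$ in $s_l$ is not zero. So we can fix $\kappa_1$ so large that $s_1\neq0$, $s_2\neq0$, $s_*>0$ and $s_\infty<0$. From now on these four numbers refer to the first shell.

{\it Choice of $\kappa_2$ and $a$.} We let $\kappa=\kappa_2\to\infty$, with $a_1=1$ and $a_2^2=\eta\kappa^{-1/2}$. Here $\eta\in[\eta_0/2,2\eta_0]$ and $\eta_0:=s_*/|\beta_1|$. The sources $S_{ln}^1-\omega_l^1\delta_{ln}(1,0)$ satisfy the hypothesis of (\ref{as4}). Therefore, for $l=1,2$,
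\begin{gather*}
(Q_l)_{11}=s_l+o(1),\qquad(Q_l)_{12}=O(\kappa^{-5/4-m}),\\
\Delta_l:=\frac{\det Q_l}{(Q_l)_{11}}=\eta\beta_l+ls_*-\omega_0^1\alpha_l\kappa^{-1/2}+O(\kappa^{-1}).
\end{gather*}
By the intermediate value theorem we can choose $\eta$ such that $\Delta_1=0$. Then
$$
\Delta_2=\Delta_2-2\Delta_1=\eta(\beta_2-2\beta_1)-\omega_0^1(\alpha_2-2\alpha_1)\kappa^{-1/2}+O(\kappa^{-1}).
$$
By (\ref{signs}) this is not zero for large $\kappa$, whether or not $\beta_2=2\beta_1$. So $Q_2$ is invertible. The kernel of $Q_1$ contains a vector $u=(u_1,1)$ with $u_1=O(\kappa^{-5/4-m})$. Formula (\ref{as3}) with $f=\frac12\sin2x$ gives
$$
\frac\pi4\hat c=\sum_ja_ju_jB\big(S_{01}^j,(f,0)\big)=-\sqrt{\eta d}\,(d+1)\,\kappa^{-5/4}+o(\kappa^{-5/4})\neq0 .
$$
Finally, the two entries in Lemma \ref{limit} are $s_\infty+o(1)$ and $-\frac12s_*\kappa+O(1)$, and they do not vanish for large $\kappa$.
\fin

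We fix these values of $\kappa_1,\kappa_2,a,u$ for the rest of the paper, and we put
$$
\Omega:=2+2\eps^2\bar c,\qquad\gamma:=2|\hat c|\,\eps^3 .
$$

\begin{Proposition}\label{star}
Let $m\notin\NN$ and let $n_0$, $C_0$ be given. For small $\eps$ there is a smooth function $t\mapsto\psi^{\ap}(t)\in\cX$, defined for $-1\leq t\leq C_0\eps^{-3}|\log\eps|$, such that
\begin{gather}
\cR:=i\partial_t\psi^{\ap}-H[\psi^{\ap}]\psi^{\ap}=O(\eps^{n_0})\quad\text{in }\cY,\label{resid}\\
\psi^{\ap}=\eps z(t)+O(\eps^{5/2})\quad\text{in }\cX,\qquad z_j(t):=e^{-i\theta_j(t)}\big(a_je_0^j+\eps u_je^{-i\Omega t}e_1^j\big),\label{lead}
\end{gather}
where $\theta_j$ is real and $\dot\theta_j=\omega_0^j+O(\eps^2)$. The associated metric satisfies
\begin{equation}\label{cap}
c^{\ap}=1+\eps^2c_0(x)+\eps^3c_1(x)\cos\Omega t+O(\eps^{7/2})
\end{equation}
for the norm $\|f\|_\infty+\|f'/\sin2x\|_{\rm Lip}$. These estimates can be differentiated in $t$ any number of times. On the compact subsets of $I$, all the derivatives of $c^{\ap}$ are bounded uniformly in $\eps$.
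\end{Proposition}

{\it Proof of Proposition \ref{star}.} We look for a formal solution
$$
\psi_j=\eps e^{-i\theta_j}\Phi_j(\tau,\theta,x),\qquad\tau=\eps^3t,\quad\theta=\Omega t,\quad\dot\theta_j=\omega_0^j+\eps^2\mu_j(\tau),
$$
where $\Phi$ and $\mu$ are power series in $\eps$. The coefficients of $\Phi$ will be trigonometric polynomials in $\theta$ with values in $\cX\cap C^\infty(I)$. All the coefficients will be smooth in $\tau$, and will grow at most polynomially together with their derivatives. The equation is
\begin{equation}\label{formal}
(H_0-\omega_0^j-2i\partial_\theta)\Phi_j=\eps^2\big[(\mu_j+2i\bar c\,\partial_\theta+i\eps\partial_\tau)\Phi_j-\mathcal N_j(\Phi)\big].
\end{equation}
Here $\mathcal N(\Phi)=\eps^{-2}(H[\eps\Phi]-H_0)\Phi$ is a series in $\eps^2$, whose coefficients are polynomial maps from $\cX$ to $\cY$. Its first term is $L[S(\Phi,\Phi)]\Phi$.

Since $m\notin\NN$, (\ref{spec}) shows that $\omega_0^j+2l$, $l\in\ZZ$, is an eigenvalue only if $l\geq0$. So the kernel of the left side of (\ref{formal}) is spanned by the $e^{-il\theta}e_l^j$, $l\geq0$. On its orthogonal complement, this operator can be inverted harmonic by harmonic from $\cY$ to $\cX$, by (\ref{hardyinf}). We write
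$$
\Phi_j=\sum_{l\geq0}\xi_{j,l}(\tau)\,e^{-il\theta}e_l^j+\Phi_j^\perp,\qquad\xi:=(\xi_{j,l})_{l\geq1}=\sum_{n\geq1}\eps^n\xi^{(n)} .
$$
We require that $\xi_{j,0}=a_j+O(\eps)$ be real, and that the mean of $\|\Phi_j\|^2$ in $\theta$ be $a_j^2$. For the moment we allow $\mu_j$ to be complex in (\ref{formal}).

Given $\xi$, this normalization, the part of (\ref{formal}) orthogonal to the kernel, and its component along $e_0^j$ determine $\xi_{j,0}$, $\Phi^\perp$ and $\mu$ recursively. We have $\xi_{j,0}=a_j+O(\eps^2)$, $\Phi^\perp=O(\eps^2)$ and $\mu_j=B(S_0,S_{00}^j)+O(\eps^2)$. The coefficient of $\eps^n$ involves only $\xi^{(1)},\dots,\xi^{(n-2)}$ in $\Phi^\perp$, and only $\xi^{(1)},\dots,\xi^{(n-1)}$ in $\xi_{j,0}$ and $\mu_j$. By (\ref{quartic}), the remaining components of (\ref{formal}) read
\begin{equation}\label{reduced}
i\partial_\tau\xi^{(n-1)}=Q\xi^{(n)}+\sum_{n'+n''=n}\mathcal C(\xi^{(n')},\xi^{(n'')})+f^{(n)},\qquad Q:=\bigoplus_{l\geq1}Q_l,
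\end{equation}
where $\xi^{(0)}=0$, $\mathcal C$ is symmetric and $\RR$-bilinear, and $f^{(n)}$ depends only on $\xi^{(1)},\dots,\xi^{(n-2)}$. We have $f^{(1)}=f^{(2)}=0$, because the terms that do not contain $\xi$ do not depend on $\theta$.

The vector $\mathcal C(\xi,\xi)$ is the gradient in $\bar\xi$ of a real cubic form, namely the cubic part of the mean in $\theta$ of $\frac12B(S(\Phi,\Phi),S(\Phi,\Phi))$. Omitting the shell indices, this form contains only the monomials $\xi_l\xi_{l'}\bar\xi_{l+l'}$, $l,l'\geq1$, and their conjugates. We take $\xi^{(1)}$ equal to $u$ for $l=1$ and to $0$ for $l\geq2$. This solves (\ref{reduced}) for $n=1$. The vector $\mathcal C(\xi^{(1)},\xi^{(1)})$ has only the component $l=2$. Moreover, since $l+l'\neq1$, the map $\mathcal M:=2\mathcal C(\xi^{(1)},\cdot)$ is $\CC$-linear and hermitian.

Let $\Pi$ be the orthogonal projector on $\ker Q$, which has finite dimension by Proposition \ref{tune}. As $Q_2$ is invertible, the equation $n=2$ is solvable and determines $(1-\Pi)\xi^{(2)}$. For $n\geq3$, the projection of (\ref{reduced}) on $\ker Q$ is
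$$
i\partial_\tau\Pi\xi^{(n-1)}=(\Pi\mathcal M\Pi)\,\Pi\xi^{(n-1)}+\text{known terms}.
$$
The matrix $\Pi\mathcal M\Pi$ is constant and hermitian, so the solution that vanishes at $\tau=0$ grows at most polynomially. The other part of (\ref{reduced}) then gives $(1-\Pi)\xi^{(n)}$. Only finitely many harmonics occur at each step.

We have solved (\ref{formal}) to all orders. We take its scalar product with $\Phi_j$ and average in $\theta$. The imaginary part gives $a_j^2\Im\mu_j=0$, so $\mu_j$ is real. We obtain $\psi^{\ap}$ by truncating the series at a sufficiently high order. Since $|\tau|\lesssim|\log\eps|$, each coefficient is $O(\eps^{-1/2})$, and the estimates follow from Lemma \ref{met}.
\fin

\section{The blue shift}

We write $H^{\ap}:=H[\psi^{\ap}]$, and we extend $c^{\ap}$ as an even $\pi$-periodic function of $x$. By (\ref{cap}), $c^{\ap}=\tilde c(t,\cos2x)$, where $\tilde c(t,\cdot)$ is bounded in $C^{3/2}([-1,1])$. We define a light ray $s(t)$ and a width $\rho(t)$ by
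$$
\dot s=c^{\ap}(t,s),\quad s(0)=\tfrac\pi4\operatorname{sign}\hat c,\qquad\dot\rho=(\partial_xc^{\ap})(t,s)\,\rho,\quad\rho(0)=\eps^8 .
$$

\begin{Lemma}\label{ray}
On the interval of Proposition \ref{star} we have $\rho(t)=(1+o(1))\,\eps^8e^{-\gamma t}$, uniformly as $\eps\to0$.
\end{Lemma}

{\it Proof of Lemma \ref{ray}.} The function $\varsigma:=s-\Omega t/2$ satisfies
\begin{align*}
\dot\varsigma&=\eps^2(c_0(s)-\bar c)+\eps^3c_1(s)\cos(2s-2\varsigma)+O(\eps^{7/2}),\\
\dot\rho/\rho&=\eps^2c_0'(s)+\eps^3c_1'(s)\cos(2s-2\varsigma)+O(\eps^{7/2}).
\end{align*}
Since $\dot s=1+O(\eps^2)$ and $\dot\varsigma=O(\eps^2)$, we can replace the explicit terms by their means in $s$, up to $O(\eps^4)$ and to the time derivative of a function of size $O(\eps^2)$. These means are $\eps^3\hat c\cos2\varsigma$ and $-2\eps^3\hat c\sin2\varsigma$. The initial value $\varsigma(0)$ is a nondegenerate attracting zero of $\hat c\cos2\varsigma$, hence $\varsigma=\varsigma(0)+O(\eps^{1/2})$. It follows that
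$$
\log\big(\rho(t)/\rho(0)\big)=-\gamma t+O(\eps^2+\eps^{7/2}|t|).
$$
\fin

We now work on the third shell. For $f\in C_0^\infty(]1,2[)$ we define the wave packet
$$
W[f](t):=\rho^{1/2}\sum_{l\geq0}f(\rho\,\omega_l)\,e^{-i\omega_ls}e_l .
$$
We fix one nonzero $f$ and write $W:=W[f]$. Then $\|W\|\simeq1$ and $\langle W,H_0W\rangle\simeq\|W\|_1\simeq\rho^{-1}$. If $\xi$ denotes the variable of $f$, we have
\begin{equation}\label{Wt}
H_0W[f]=\rho^{-1}W[\xi f],\qquad i\partial_tW[f]=\dot s\,H_0W[f]+i\frac{\dot\rho}\rho\,W\big[\xi f'+\tfrac12f\big].
\end{equation}
In particular $\|\partial_t^jW\|\lesssim\rho^{-j}$ for $j\leq2$. For $-\frac12\leq t\leq0$ this holds for every $j$, because the ray is then away from the ends of $I$.

\begin{Proposition}\label{packet}
There is $\tilde W$ such that
$$
\|\tilde W-W\|\lesssim\rho,\qquad\|\tilde W\|_1\lesssim\rho^{-1},\qquad\|(i\partial_t-H^{\ap})\tilde W\|\lesssim\rho^{1/2}.
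$$
When $s(t)\in\pi\ZZ$ we have $\|x^2W\|\lesssim\rho^2$.
\end{Proposition}

{\it Proof of Proposition \ref{packet}.} We write $c$, $b$ for $c^{\ap}$, $b^{\ap}$, and all the remainders are measured in $L^2$. Let $X:=\cos2x-\cos2s$. By (\ref{rec}) and the Taylor formula,
$$
XW[f]=-2i\rho\sin2s\;W[f']+O(\rho^2),
$$
where the remainder contains only frequencies $O(1/\rho)$. We deduce that $\||X|^\alpha W[f]\|\lesssim\rho^\alpha$ for $0\leq\alpha\leq2$, which proves the last assertion, and that
$$
[H_0,X]W[f]=2i\sin2s\;W[f]+O(\rho).
$$
We expand $\tilde c$ at $\cos2s$, and we use $c'J=\tilde c'(\cos2x)[H_0,X]$. This gives
$$
cW[f]=c(s)W[f]+i\rho\,c'(s)W[f']+O(\rho^{3/2}),\qquad c'JW[f]=-ic'(s)W[f]+O(\rho^{1/2}).
$$
Now $H^{\ap}=cH_0+\frac12c'J+\Gamma$, with $\Gamma:=(b-c)V$. Hence
$$
H^{\ap}W=c(s)H_0W+ic'(s)W\big[\xi f'+\tfrac12f\big]+\Gamma W+O(\rho^{1/2}),
$$
and (\ref{Wt}) yields $(i\partial_t-H^{\ap})W=-\Gamma W+O(\rho^{1/2})$. The matrix $\Gamma$ anticommutes with $J$, is Lipschitz, and vanishes at both ends. So $H_0\Gamma+\Gamma H_0$ is bounded by (\ref{comm}). For $W_1:=(2c(s))^{-1}\Gamma H_0^{-1}W$ we therefore have
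$$
i\partial_tW_1=\tfrac12\Gamma W+O(\rho),\qquad H^{\ap}W_1=-\tfrac12\Gamma W+O(\rho),
$$
and we take $\tilde W:=W+W_1$.
\fin

\section{Energy estimates and growth of the curvature}

From now on $\psi^{\ap}$ has a third component, equal to zero. The linearization of (\ref{dirac}) at $\psi^{\ap}$ contains the $\RR$-linear operator
$$
\cK h:=\cT_{\psi^{\ap}}(\psi^{\ap},h,\psi^{\ap}),\qquad\|\cK h\|\lesssim\eps^2\|h\| .
$$
It could make the errors grow at the rate $\eps^2$, which is much larger than $\gamma$. The next lemma shows that its effect on the $L^2$ norm is a time derivative, apart from the contribution of the two ground states. We put $|h|_0:=|\langle e_0^1,h_1\rangle|+|\langle e_0^2,h_2\rangle|$.

\begin{Lemma}\label{nf}
There are real quadratic forms $\cB_t$ on $L^2$, with $|\cB_t(h)|\lesssim\eps^2\|h\|^2$, that have the following property. If $H(t)=H_0+L(f_1,f_2)$ with $|f_1,f_2|_*\lesssim\eps^2$, and $h\in C^1(\cH^1)$, then
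$$
\Big|\frac d{dt}\cB_t(h)-2\Im\langle h,\cK h\rangle\Big|\lesssim\eps^{7/2}\|h\|^2+\eps^2|h|_0^2+\eps^2\|h\|\,\|(i\partial_t-H)h\| .
$$
\end{Lemma}

{\it Proof of Lemma \ref{nf}.} By (\ref{lead}) and Lemma \ref{met}, $\cK h=\eps^2L[2\Re S(z,h)]z+O(\eps^{7/2}\|h\|)$. Then (\ref{quartic}) gives
$$
2\Im\langle h,\cK h\rangle=-2\eps^2\Im\cQ(z,h)+O(\eps^{7/2}\|h\|^2),\qquad\cQ(z,h):=B(S(z,h),S(z,h)).
$$
We regard $z$ as a variable in the span of the four vectors $e_0^j,e_1^j$. Then $\cQ$ is $\CC$-quadratic in $\bar z$ and in $h$. Let $\cD$ be the derivative along the free flow $(z,h)\mapsto(e^{-itH_0}z,e^{-itH_0}h)$. We say that a quadratic form in $h$ is {\it smoothing} if its symmetric bilinear form is $O(\|h\|_{-1}\|\tilde h\|)$.

We first show that $\cQ$ is a $\cD$-derivative, up to a smoothing form. With the notation (\ref{PRY}) and $\mathcal I:=\int_0^x(H_0z)^*h$,
$$
\cQ=\int\big(\tfrac12\nu'P^2+\nu PY\big)+2\int\big(\nu'P+\nu Y+\nu'\mathcal I\big)\mathcal I .
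$$
The second integral is smoothing. Indeed, $\nu'Jz$, $\nu Vz$ and $H_0z$ belong to $\cH^1$, and $\cH^1$ is stable under multiplication by the scalar functions of $H^1(I)$, such as the primitives of $L^2$ functions. Next, the free equation gives $\cD R=-iP'$ and $\cD P=iR'+2i\tilde Y$. Hence
$$
\int\big(\tfrac12\nu'P^2+\nu PY\big)+\frac i2\cD\int\nu PR=\int\big(\tfrac14\nu'(P^2+R^2)+\nu(PY-R\tilde Y)\big).
$$
The last integrand is unchanged when $h$ is replaced by $Jh$. So it equals $h^T\Gamma h$, where $\Gamma$ is symmetric and commutes with $J$. The matrices $\Gamma$ and $[H_0,\Gamma]=J\Gamma'+[V,\Gamma]$ are Lipschitz and vanish at both ends, since $\Gamma=O(x^8y^{2+2m})$ with corresponding bounds on its derivatives. They preserve $\cH^1$, and
$$
\cD\int(H_0^{-1}h)^T\Gamma h=-2i\int h^T\Gamma h+i\int(H_0^{-1}h)^T[H_0,\Gamma]h,
$$
where the two integrals that contain $H_0^{-1}$ are smoothing. We conclude that
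$$
\cQ=\cD\Big(-\frac i2\int\nu PR+\cQ_1\Big)+\cQ_2,\qquad\cQ_1,\cQ_2\text{ smoothing}.
$$

We now split $h=h^++h^-$ according to the sign of $H_0$, and $\cQ_2$ into the corresponding parts $++$, $+-$, $--$. All our forms are invariant when $z_j$ and $h_j$ are multiplied by the same phase. So, by (\ref{spec}), each part $\mathfrak q$ satisfies $\mathfrak q(t+\pi)=e^{i\alpha}\mathfrak q(t)$ along the free flow, with $\alpha=0$, $2\pi m$, $4\pi m$ respectively. We have
\begin{align*}
\mathfrak q&=\cD\Big(\frac1{e^{i\alpha}-1}\int_0^\pi\mathfrak q(t)\,dt\Big)&&\text{if }e^{i\alpha}\neq1,\\
\mathfrak q&=\cD\Big(\frac1\pi\int_0^\pi t\,\mathfrak q(t)\,dt\Big)+\frac1\pi\int_0^\pi\mathfrak q(t)\,dt&&\text{if }e^{i\alpha}=1,
\end{align*}
and these integrals are smoothing. The part $+-$ is of the first kind, since $m\notin\NN$. If the part $--$ is of the second kind, its mean is zero, because all its frequencies have the same sign. The mean of the part $++$ contains only the monomials $\bar z_l\bar z_{l'}h_nh_{n'}$ in the mode coefficients with $n+n'=l+l'$ and $n,n'\geq0$. At $z=z(t)$ the coefficients with $l=1$ are $O(\eps)$, so this mean is $O(|h|_0^2+\eps^2\|h\|^2)$. Thus, at $z=z(t)$,
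$$
\cQ=\cD\mathfrak b+O(|h|_0^2+\eps^2\|h\|^2),\qquad\mathfrak b=-\frac i2\int\nu PR+\text{a smoothing form}.
$$

We put $\cB_t(h):=-2\eps^2\Im\mathfrak b(z(t),h)$. We have $i\dot z=H_0z+O(\eps^2)$, so it remains to check that $L=L(f_1,f_2)$ contributes $O(\eps^2\|h\|^2)$ to the derivative of $\mathfrak b$. For the smoothing part this follows from $\|Lh\|_{-1}\lesssim\eps^2\|h\|$. The matrix of $\nu PR$ anticommutes with $J$, is Lipschitz, and vanishes at both ends. As $L$ is real and symmetric, its contribution to this term is given by the anticommutator (\ref{comm}), which is $O(\eps^2)$.
\fin

{\it Proof of Theorem \ref{main}.} Let $q\geq6$ be an integer, which will be chosen at the end. We put
$$
p:=\eps^{7q},\qquad T_*:=(4q-8)\gamma^{-1}|\log\eps|,
$$
and we apply Proposition \ref{star} with $n_0=20q$. By Lemma \ref{ray} we have $\rho(T_*)\simeq\eps^{4q}$ and, on $[-1,T_*]$,
\begin{equation}\label{sizes}
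\rho\lesssim\eps^8,\qquad p\rho^{-3/2}\lesssim\eps^6,\qquad\eps^{7/2}T_*=o(1).
\end{equation}
Let $\chi(t)$ be a smooth function, equal to $0$ for $t\leq-\frac12$ and to $1$ for $t\geq-\frac14$. Let $\psi$ be the solution of (\ref{forced}) with
$$
F:=(1-\chi)\cR+ip\dot\chi W,\qquad\psi=\psi^{\ap}\text{ for }t\leq-\tfrac12 .
$$
It solves the Einstein--Dirac system for $t\geq-\frac14$. We write $H:=H[\psi]$ and $v:=\psi-\psi^{\ap}=(w,\varphi)$, where $w$ is the part in the first two shells and $\varphi=\psi_3$. Then
\begin{equation}\label{eqv}
(i\partial_t-H)v=\Xi-\chi\cR+ip\dot\chi W,\qquad\Xi:=(H-H^{\ap})\psi^{\ap}.
\end{equation}
We assume that, on some interval $[-1,t_1]\subset[-1,T_*]$,
\begin{equation}\label{boot}
\|\psi\|_1\leq\eps_0,\qquad\|v\|\leq Kp,\qquad\|v_{tt}\|\leq Kp\rho^{-2}.
\end{equation}
We shall improve these bounds when $K$ is large and $\eps$ is small. The implicit constants may depend on $K$, but the constants denoted by $C$ do not.

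{\it Step 1: elliptic estimates.} The Taylor formula with step $\rho$ gives $\|v_t\|\lesssim p\rho^{-1}$. By Lemma \ref{met},
\begin{gather*}
\|x^{-1/2}\Xi\|\lesssim\eps\|v\|_1,\qquad\|\Xi_t\|\lesssim\eps\|v\|_1+\eps\|\psi\|_1\|v_t\|_1,\\
\|H_tv\|\lesssim\|\psi\|_1\|\psi_t\|_1\|v\|_1 .
\end{gather*}
We apply (\ref{ell}) to (\ref{eqv}) and to its time derivative. We obtain successively
\begin{equation}\label{ellv}
\|v\|_1\lesssim p\rho^{-1},\qquad\|v_t\|_1\lesssim p\rho^{-2},\qquad[v]_{1/2}+\|x^{-1/2}v_t\|\lesssim p\rho^{-3/2}.
\end{equation}
In particular $\|\psi\|_1+[\psi]_{1/2}\leq C\eps$. This improves the first bound in (\ref{boot}), and shows that $H$ satisfies the hypothesis of Lemma \ref{nf}. We also get
\begin{equation}\label{H0vt}
H_0v_t=iv_{tt}+O(\eps^2p\rho^{-2}).
\end{equation}

{\it Step 2: the star.} We have
\begin{equation}\label{diffH}
H-H^{\ap}=\int_0^1\cT_{\psi^{\ap}+\alpha v}(\psi^{\ap}+\alpha v,\,v,\,\cdot\,)\,d\alpha .
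\end{equation}
Hence (\ref{tri}) gives $\Xi=\cK w+O(\|v\|_1\|x^{-1/2}v\|)=\cK w+O(\eps^6p)$. For $j=1,2$ we remove the phase by writing
$$
w_j=h_j+i\eta_j\psi_j^{\ap},\qquad\eta_j:=\|\psi_j^{\ap}\|^{-2}\,\Im\langle\psi_j^{\ap},w_j\rangle .
$$
The metric does not depend on the phases of the shells, so $\cK w=\cK h$. From (\ref{resid}) and (\ref{eqv}),
$$
\frac d{dt}\langle\psi_j^{\ap},w_j\rangle=-i\langle\Xi_j,w_j\rangle-i\langle\psi_j^{\ap},\Xi_j\rangle+O(\|\cR\|).
$$
We deduce that
\begin{equation}\label{eta}
\eps|\dot\eta_j|\lesssim\eps^2\|h\|+\eps^6p,\qquad(i\partial_t-H)h_j=(\cK h)_j+\dot\eta_j\psi_j^{\ap}+O(\eps^6p).
\end{equation}
By construction $\Im\langle\psi_j^{\ap},h_j\rangle=0$, so the term $\dot\eta_j\psi_j^{\ap}$ does not contribute to the derivative of $\|h\|^2$. The charges $\|\psi_j\|^2$ and $\|\psi_j^{\ap}\|^2$ coincide at $t=-1$, and their derivatives are $O(\|\cR\|)$. Therefore $\Re\langle\psi_j^{\ap},h_j\rangle=O(p^2)$, and (\ref{lead}) gives $|h|_0\lesssim\eps\|h\|+p^2/\eps$. Now Lemma \ref{nf} yields
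$$
\frac d{dt}\big(\|h\|^2-\cB_t(h)\big)\lesssim\eps^{7/2}\|h\|^2+\eps^6p\|h\|+p^4\lesssim\eps^{7/2}\big(\|h\|^2+\eps^5p^2\big).
$$
By the Gronwall lemma and (\ref{sizes}), $\|h\|\lesssim\eps^{5/2}p$. We integrate the first inequality of (\ref{eta}) and conclude that
\begin{equation}\label{west}
\|w\|\lesssim\eps p .
\end{equation}

{\it Step 3: the packet.} We have $(i\partial_t-H)\varphi=ip\dot\chi W$. By (\ref{diffH}) and (\ref{tri}),
$$
\|(H-H^{\ap})\tilde W\|\lesssim\|x^{-1/2}v\|\,\rho^{-1}\lesssim\eps^6 .
$$
Then Proposition \ref{packet} gives $(i\partial_t-H)(\varphi-p\chi\tilde W)=O(\eps^4p)$. Since $H$ is self-adjoint, we obtain the first of the estimates
\begin{equation}\label{phiest}
\|\varphi-p\chi W\|\lesssim\eps^{1/2}p,\qquad\|\partial_t(\varphi-p\chi W)\|\lesssim\eps^{1/4}p\rho^{-1}.
\end{equation}
The second one follows by interpolation with the bounds on the second time derivatives. Together with (\ref{west}), this gives $\|v\|\leq Cp$.

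{\it Step 4: the second time derivative.} Here we need the exact rate of growth. We now put $h:=v_{tt}$, and we say that a term is {\it negligible} if its $L^2$ norm is $O(\eps^{7/2}p\rho^{-2})$. By (\ref{sizes}), the terms of size $p\rho^{-3/2}$, $p^2\rho^{-7/2}$ or $p^3\rho^{-5}$ are negligible, and so are those of size $\|v\|_1$. We differentiate (\ref{eqv}) twice:
$$
(i\partial_t-H)h=2H_tv_t+H_{tt}v+\Xi_{tt}+\partial_t^2(ip\dot\chi W-\chi\cR),
$$
where $H_t=\cT_\psi(\psi,\psi_t,\cdot)$ and $H_{tt}=\cT_\psi(\psi,\psi_{tt},\cdot)+d^2H[\psi](\psi_t,\psi_t)$. From (\ref{tri}),
\begin{align*}
\|(H_t-H^{\ap}_t)v_t\|&\lesssim\big(\|x^{-1/2}v_t\|+\|v\|_1\big)\|v_t\|_1,\\
\|H_{tt}v\|&\lesssim\|h\|\,[v]_{1/2}+\big(1+\|v_t\|_1^2\big)\|v\|_1,\\
\|\Xi_{tt}-\cK h\|&\lesssim\|h\|\,[v]_{1/2}+\|x^{-1/2}v_t\|\big(1+\|v_t\|_1\big)+\|v\|_1 .
\end{align*}
In the last line we have used $\|d^2H[\psi](v_t,\xi)\psi^{\ap}\|\lesssim\|x^{-1/2}v_t\|\|\xi\|_1$, which follows by differentiating in $\psi$ the case $(\alpha,\beta)=(0,\frac12)$ of (\ref{tri}). By (\ref{ellv}), the three right sides are negligible. Moreover $H_t^{\ap}-c_t^{\ap}H_0$ is a bounded matrix. So (\ref{cap}) and (\ref{H0vt}) give
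\begin{equation}\label{eqh}
(i\partial_t-H)h=-4i\eps^3c_1\sin(\Omega t)\,h+\cK h+G,
\end{equation}
where $G$ is the sum of a negligible term and of a term of norm at most $Cp\rho^{-2}\mathbf 1_{\{t\leq0\}}$.

We replace the coefficient $c_1\sin\Omega t$ by its mean along the light rays. For this we define real functions $g_1,g_2$ and a hermitian matrix $\mathcal G$ by
$$
g_2+ig_1:=2e^{-2ix}\int_0^x\big(c_1(x')e^{2ix'}-\hat c\big)dx',\qquad\mathcal G:=g_1\cos\Omega t+g_2\sin\Omega t\;iJ .
$$
The definition of $\hat c$ shows that $g_2$ vanishes at both ends. Hence $\Gamma:=g_2JV$ is Lipschitz. This matrix is real symmetric and anticommutes with $J$ and with $V$. By (\ref{comm}),
\begin{align*}
\partial_t\mathcal G+i[H,\mathcal G]={}&2c_1\sin\Omega t+2\sin(\Omega t)\,\Gamma\\
&+2\hat c\,\big(\sin2x\cos\Omega t\;iJ-\cos2x\sin\Omega t\big)+O(\eps^2).
\end{align*}
The matrix in parentheses has norm at most $1$. To deal with the term in $\Gamma$, we note that $H\Gamma v_t=-i\Gamma h+O(\eps^2p\rho^{-2})$ by (\ref{comm}) and (\ref{H0vt}). Therefore
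$$
\frac d{dt}\Re\langle\Gamma v_t,h\rangle=2\langle h,\Gamma h\rangle+O(\eps^2p^2\rho^{-4}).
$$
Formula (\ref{H0vt}) also shows that $|h|_0\lesssim\eps^2p\rho^{-2}$. We introduce the energy
$$
\mathcal E:=\|h\|^2+4\eps^3\langle h,\mathcal Gh\rangle-4\eps^3\sin(\Omega t)\,\Re\langle\Gamma v_t,h\rangle-\cB_t(h)=\|h\|^2+O(\eps^2p^2\rho^{-4}).
$$
When we differentiate it by means of (\ref{eqh}) and Lemma \ref{nf}, the terms in $c_1$, in $\Gamma$ and in $\cK$ cancel. Since $8|\hat c|\eps^3=4\gamma$, we are left with
$$
\dot{\mathcal E}\leq4\gamma\,\mathcal E+\big(O(\eps^{7/2})+CK\mathbf 1_{\{t\leq0\}}\big)p^2\rho^{-4}.
$$
By Lemma \ref{ray}, $\rho^{-4}$ grows at the same rate $4\gamma$. Hence $\|v_{tt}\|^2\leq(CK+o(1))p^2\rho^{-4}$.

If $K$ is large, the three bounds (\ref{boot}) have been improved. By Proposition \ref{cauchy}, the solution exists on $[-1,T_*]$ and satisfies all the estimates above. It is smooth for $t\geq0$ by Proposition \ref{regul} below, and (\ref{close}) follows from Lemma \ref{met}.

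{\it Step 5: the curvature.} We choose $T\in[T_*-10,T_*-4]$ such that $s(T)\in\pi\ZZ$. At this time $\rho\simeq\eps^{4q}$ and $p\simeq\rho^{7/4}$. Let $R_0$ be a large constant. By (\ref{cM}),
$$
M(T,R_0\rho)=\int_0^{R_0\rho}\sigma^{-1}\Re\,(i\psi^*\psi_t)\,dx .
$$
The first two shells contribute $o(p^2/\rho)$, because $\psi^{\ap}$ and $\psi^{\ap}_t$ are $O(x^4)$, $\|w\|\lesssim\eps p$ and $\|w_t\|\lesssim p/\rho$. By (\ref{phiest}), (\ref{Wt}) and the last assertion of Proposition \ref{packet}, the third shell contributes
$$
p^2\int_0^{R_0\rho}\Re\,W^*H_0W\,dx+o(p^2/\rho)\;\geq\;\frac{p^2}\rho\big(\|W\|^2-CR_0^{-2}-o(1)\big).
$$
We fix $R_0$ large enough. At the point $t=T$, $x=R_0\rho$ we obtain
$$
\frac{2M}{r^3}\gtrsim p^2\rho^{-4}\simeq\eps^{-2q}.
$$
This gives (\ref{large}) if $q>k$.

{\it Step 6: the initial size.} Let $k'$ be the integer given by Proposition \ref{regul}; it does not depend on $q$. We have $\|x^{-1/2}\partial_t^jF\|\lesssim\eps^{7q-8j-4}$. We choose $q$ so large that this is $O(\eps)$ for $j\leq k'+1$. The last assertion of Proposition \ref{cauchy}, with $t_0=-\frac12$, gives $\sum_{j\leq k'}\|\partial_t^j\psi(0)\|_1\lesssim\eps$, and (\ref{small}) follows.
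\fin

\section{Appendix. Regularity at the center and at infinity}

\begin{Proposition}\label{regul}
Let $\psi\in C^\infty([0,T];\cH^1)$ solve (\ref{dirac}), (\ref{constr}), (\ref{bcg}), with $\|\psi\|_1\leq\eps_0$. Then $g$ and the fields $\Psi_{j,n}$ are smooth on $[0,T]\times\RR^3$. For each $k$ there is $k'$, depending only on $k$ and on the $\kappa_j$, such that $\mathbf D_k\lesssim\delta$ whenever $\delta:=\sum_{j\leq k'}\|\partial_t^j\psi(0)\|_1\leq1$.
\end{Proposition}

{\it Proof of Proposition \ref{regul}.} Every statement below holds for all the time derivatives. Each step uses finitely many more of them, and gives a bound $O(\delta)$ at $t=0$ if $k'$ is large enough.

We differentiate (\ref{dirac}) in time, and we apply (\ref{ell}) and (\ref{hardy}) with $\alpha=1,\dots,\kappa_j-1$. This gives $\psi_j=O(x^{\kappa_j-1/2})$, and then $M=O(x^{10})$ by (\ref{cM}). The function $\chi:=\sqrt c\,\psi_j$ satisfies
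\begin{equation}\label{ode}
J\chi'+A^{-1/2}V\chi=ic^{-1/2}\partial_t(c^{-1/2}\chi).
\end{equation}
We write $\chi=(x^{\kappa_j}f_j,\;x^{\kappa_j+1}\tilde f_j)$ and $M=x^3\mu$. The first row of (\ref{ode}) shows that the second component of $\chi$ is $O(x^{\kappa_j+1/2})$. The second row then gives $f_j'=O(x^{1/2})$. So $f_j$ is continuous up to $x=0$, and the first row shows that $\tilde f_j$ is continuous too. The same is true of $\mu$ and $c$. In the variable $\zeta=x^2$, equations (\ref{ode}) and (\ref{cM}) take the form
$$
\partial_\zeta f_j=F_1,\quad\partial_\zeta c=F_2,\quad\big(\zeta\partial_\zeta+\kappa_j+\tfrac12\big)\tilde f_j=F_0+\zeta F_3,\quad\big(\zeta\partial_\zeta+\tfrac32\big)\mu=\zeta F_4 .
$$
The $F_i$ are smooth functions of $\zeta$, of the unknowns and of their first time derivatives. They vanish for the trivial solution, and $F_0$ involves only $f_j$ and $c$.

Suppose that all the unknowns are $C^n$ in $\zeta$ up to $\zeta=0$. Then $f_j$ and $c$ are $C^{n+1}$, while $\zeta\partial_\zeta\tilde f_j$ and $\zeta\partial_\zeta\mu$ are $C^n$. So $F_0$, $\zeta F_3$ and $\zeta F_4$ are $C^{n+1}$. For $\alpha>0$, the bounded solution of $(\zeta\partial_\zeta+\alpha)f=F$ is $\int_0^1\theta^{\alpha-1}F(\theta\zeta)d\theta$. Hence $\tilde f_j$ and $\mu$ are $C^{n+1}$. By induction all the unknowns are smooth functions of $(t,x^2)$. Since $x^{\kappa_j-1}\Upsilon_{j,n}$ is a polynomial in the cartesian coordinates, (\ref{metric}) and (\ref{ansatz}) are smooth at the center, with the required bounds.

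Away from the center, $\psi$, $M$ and $c$ are bounded. Equations (\ref{ode}) and (\ref{cM}) express their derivatives $\cos x\,\partial_x$ as functions of themselves and of their time derivatives, with coefficients that are smooth up to $x=\pi/2$. By induction, all the derivatives $(\cos x\,\partial_x)^l\partial_t^n$ of $\psi$, $A-1$ and $\sigma-1$ are bounded. The static frame of $g_0$ consists of $\cos x\,\partial_t$, $\cos x\,\partial_x$ and $\cot x\,\nabla_{S^2}$, and its connection coefficients are bounded in this region together with their derivatives. This gives the estimate of $\mathbf D_k$.
\fin

\end{document}
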